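\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Lam}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\Up}{\mathsf U}
\newcommand{\Dn}{\mathsf D}
\newcommand{\Lk}{\mathsf L}

\begin{document}
\title{Gapped frustration-free models for all integer Hall conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Frustration-free Hamiltonians are the standard representatives of gapped quantum phases. It has been conjectured that chiral phases have no such representatives of finite range, and this is known for commuting projectors and for free fermions. We disprove the conjecture. For every integer $\nu$, we construct frustration-free fermion Hamiltonians on two-dimensional tori, with a fixed interaction range and a fixed number of modes per site, which have a unique ground state, a uniform spectral gap and Hall conductance $\nu$. The models are interacting and not translation invariant. Their gap comes from the drift mechanism of the Product Vacua with Boundary States (PVBS) models. We also show that the many-body Chern number vanishes whenever a finite-size criterion of Knabe type is satisfied.
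\end{abstract}

\section{Introduction}

The subject of this paper is the question of which gapped phases contain a frustration-free Hamiltonian. Bachmann and Nachtergaele \cite{BN} proposed the PVBS models as frustration-free representatives of gapped phases. The higher-dimensional versions were studied in \cite{BHNY}, and Lemm and Nachtergaele \cite{LN} used a finite-size criterion to prove a bulk gap for any number of species at small anisotropy parameters. The reach of this approach to the classification of phases depends on what is lost by assuming frustration-freeness.

The common expectation is that one loses the chiral phases, and in particular the quantum Hall effect. Sengoku, Po and Watanabe \cite{SPW} state this as a conjecture: \emph{a gapped frustration-free Hamiltonian with finite-range terms cannot realize a chiral phase.} Part of the evidence is the theorem of Lemm and Mozgunov \cite{LM} that the gap of a frustration-free system with boundary cannot close like the inverse length, as the gap of a chiral edge mode would.

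We show that the conjecture is false. Every integer quantum Hall phase contains a gapped frustration-free Hamiltonian of finite range. As in \cite{LN}, we use periodic boundary conditions, so the gap is a bulk gap. The distinction matters: our second result says that the Chern number does vanish if small open subsystems have sufficiently large gaps.

\subsection{Setup}

Let $\Lam_L=(\Z/L\Z)^2$ with the $\ell^\infty$ distance $d$, and place $n$ fermion modes at each site. A \emph{frustration-free Hamiltonian of range $R$} is an operator
\[
H_L=\sum_{x\in\Lam_L}h_x,\qquad \ker H_L\neq\{0\},
\]
where $h_x$ is an orthogonal projection that conserves the particle number and is supported within distance $R$ of $x$. Its gap $\gamma_L$ is its smallest positive eigenvalue.

We use the usual notion of phase \cite{BMNS}. Two sequences of Hamiltonians are \emph{in the same phase} if they are joined by continuous, piecewise $C^1$ paths $\sum_x\sum_{r\ge0}\Phi_{x,r}(s)$ with the following properties, uniformly in $L$ and $s$.
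\begin{itemize}
\item $\Phi_{x,r}(s)$ is self-adjoint, conserves the particle number, and is supported within distance $r$ of $x$.
\item $\|\Phi_{x,r}(s)\|+\|\Phi'_{x,r}(s)\|$ decays exponentially in $r$.
\item The ground state is unique and the gap above it is bounded below.
\end{itemize}
In the limit $L\to\infty$, the Hall conductance (in units of $e^2/h$) is an integer that depends only on the phase \cite{HM,BBDF,KS}. For a band insulator it is the Chern number of the filled bands \cite{TKNN}.

\subsection{Main results}

The Hall conductance is known to vanish in the following cases.
\begin{itemize}
\item For commuting local terms, by Kapustin and Fidkowski \cite{KF}; see also \cite{ZLB}.
\item For frustration-free free fermions of finite range, by Bachmann, Du and Fraas \cite{BDF}; see also \cite{CMST,DR}.
\end{itemize}
The frustration-free Hall models that we are aware of have interactions of infinite range \cite{Ki,KM,SPW} or infinite-dimensional sites \cite{DW}. Our main result shows that neither is needed.

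\begin{thm}[Frustration-free Hall insulators]\label{thm:main}
For every $\nu\in\Z$ there exist $n,R$ and $\gamma>0$ such that the following holds. For each $L\in\{8,16,32,\dots\}$ there is a frustration-free Hamiltonian $H_L$ of range $R$, with $n$ modes per site, such that
\[
\dim\ker H_L=1,\qquad \gamma_L\ge\gamma .
\]
The sequence $(H_L)$ is in the same phase as a translation-invariant band insulator with Chern number $\nu$.
\end{thm}

For the second result, let $H_L(\theta)$, $\theta\in(\mathbb R/2\pi\Z)^2$, be the Hamiltonian with boundary conditions twisted by $e^{i\theta_1},e^{i\theta_2}$ along two seams, as in \cite{KF}. For $B\subset\Lam_L$ set $H_B=\sum_{x\in B}h_x$.

\begin{thm}[A local gap excludes the Hall effect]\label{thm:nogo}
Let $H_L$ be frustration-free of range $R$, let $m+2R\le L/2$, and set $C_R=4R(4R+1)^2$. Suppose that $H_B^2\ge\gamma H_B$ for all $m\times m$ squares $B$, with $\gamma>C_R/m$. Then every $H_L(\theta)$ is frustration-free with gap at least $\gamma-C_R/m$, and the bundle $\theta\mapsto\ker H_L(\theta)$ has Chern number zero.
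\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The terms $h_x$ in Theorem \ref{thm:main} depend on $x$ and $L$. Translation invariance is assumed neither in the conjecture of \cite{SPW} nor in the theorem of \cite{KF}. We do not know whether a translation-invariant example exists.
\item Commuting projections satisfy $H_B^2\ge H_B$, so for large $L$ Theorem \ref{thm:nogo} contains the frustration-free case of \cite{KF}. It allows degenerate ground states, and its proof also applies to spin systems with an on-site $U(1)$ symmetry.
\item Together, the theorems show that the gap of our models cannot be obtained from this finite-size criterion at any scale $m$. There is no conflict with \cite{LM}, which does not prevent open subsystems from having very small gaps.
\end{enumerate}
\end{rmk}

\subsection{Comments on the proof strategy}

A single PVBS particle on a chain obeys the constraints $\psi(k)=t\psi(k+1)$. Take $0<t<1$ and add the constraint $\psi(T)=0$ at the far end. The sum of the squared violations is then at least $(1-t)^2\|\psi\|^2$, whatever the length $T$. Now insert source terms, $\psi(k)=t\psi(k+1)+s_k$. These local equations have a solution with $\psi(0)=0$ exactly when $\sum_kt^ks_k=0$. A drifting particle can therefore test a nonlocal equation without closing the gap.

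We start from a Chern insulator $\Omega$ characterized by equations $A_{x\al}\Omega=0$, where $A_{x\al}$ is linear in the fermion operators and has Gaussian tails. Such tails are familiar from the Kapit--Mueller model \cite{KM}. Each equation is tested by an auxiliary particle that drifts through a network of wires and leaves a trail. The source terms are the tails of $A_{x\al}$. A term at distance $r$ is produced in $O(r\log r)$ local steps, and Gaussian decay allows every step to have a small amplitude.

Two difficulties arise. First, truncations of the $A_{x\al}$ do not anticommute, so we need locks that fix the order in which they act. Second, the number of modes per site is bounded, so particles must share wires and can obstruct each other. We arrange that some particle in every jam can move. Even so, a large jam may have only one movable particle, and then its energy is of order one. Stability theorems such as \cite{MZ} do not cover this situation, so in Section \ref{sec:crit} we prove a gap criterion that does. We construct the model in Section \ref{sec:model}, verify the criterion in Section \ref{sec:verify}, and prove Theorem \ref{thm:nogo} in Section \ref{sec:nogo}.

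Several devices are borrowed: computations stored in ground states \cite{KSV}, hierarchical layouts of such computations \cite{CPW}, the dyadic splitting of a kernel \cite{GR}, ordered locks as a protection against deadlock \cite{D}, and the description of a ground state by creation operators \cite{KT,Y}.

\section{A gap criterion}\label{sec:crit}

The construction has one parameter, a large even integer $\ell$, and we set $t=e^{-\ell}$. We write $C$ for constants independent of $\ell$ and $L$, and $K$ for quantities bounded by $\ell^C$. Both may change from line to line. In particular $K\sqrt t$ is as small as we wish, uniformly in $L$.

\subsection{The reference insulator}

For $k\in\mathbb R^2$ define $\varphi(k)\in\C^2$ by
\[
\varphi_a(k)=c_0\sum_{m\in\Z}e^{-\pi(k_1+m+a/2)^2}e^{2\pi imk_2},\qquad a=0,1.
\]
Up to nonvanishing factors these are Jacobi theta functions. Modulo $\Z^2$, the only zero of $\varphi_0$ is $(\frac12,\frac12)$ and the only zero of $\varphi_1$ is $(0,\frac12)$. We may therefore fix $c_0>0$ so that $\omega:=|\varphi|^2\ge1$. The vector $\varphi$ is periodic in $k_2$, and $\varphi(k_1+1,k_2)=e^{-2\pi ik_2}\varphi(k)$. Hence $M=\varphi\varphi^*$ is periodic, and the projections $P=M/\omega$ and $1-P$ have Chern number $\pm1$. Integrating first in $k_2$ gives
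\begin{equation}\label{eq:fourier}
\int_{[0,1]^2}M_{ab}(k)e^{-2\pi iz\cdot k}\,dk
=\frac{c_0^2}{\sqrt2}(-1)^{z_1z_2}\,i^{(a+b)z_1}\,e^{-\frac\pi2z_1^2-\frac\pi2(z_2+\frac{a-b}2)^2}.
\end{equation}
The entries of $M'=\omega(1-P)$ are those of $M$, permuted and with signs.

We regard these symbols as convolution operators on $\ell^2(\Lam_{\ell L};\C^2)$, with standard basis $\delta_r$. Let $\Omega$ be the Fermi sea in which the range of $1-P$ is filled. It is annihilated by the operators
\[
\xi_i:\quad c(P\delta_r),\ c^*((1-P)\delta_r),\qquad\qquad A_i:\quad c(M\delta_r),\ c^*(M'\delta_r).
\]
Next we group the points of $\Lam_{\ell L}$ into $\ell\times\ell$ squares, which become the sites of $\Lam_L$. Each site $y$ then has $2\ell^2$ \emph{physical} modes $c_{y\beta}$, and we write $i=(x,\al)$ with $1\le\al\le4\ell^2$. Let $c^\al$ stand for $c$ or $c^*$, according to the type of $A_{x\al}$.

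Since $\ell$ is even, the sign $(-1)^{z_1z_2}$ depends only on $z$ modulo $\ell\Z^2$. Periodizing \eqref{eq:fourier} therefore gives a product formula,
\begin{equation}\label{eq:A}
A_{x\al}=\sum_{y,\beta}g^1_{\al\beta}(y_1-x_1)\,g^2_{\al\beta}(y_2-x_2)\,c^\al_{y\beta},\qquad
|g^\mu_{\al\beta}(z)|\le Ce^{-\ell^2(|z|-1)_+^2},
\end{equation}
where $|z|$ is the distance to $0$ in $\Z/L\Z$. We write $A^S_{x\al}$ for the sum restricted to $y\in S$.

We have $\{\xi_i,\xi_j\}=0$. The matrix $\Gamma_{ij}=\{\xi_i,\xi_j^*\}$ is built from the kernels of $P$ and $1-P$, and $\xi_i=\sum_jQ_{ij}A_j$ with $Q$ built from the kernel of $\omega^{-1}$. The symbols are analytic, so for large $\ell$
\begin{equation}\label{eq:Gamma}
\sum_j\big(|\Gamma_{ij}|+|Q_{ij}|\big)e^{d(i,j)}\le C .
\end{equation}
Here and below an index is identified with its site when we measure distances. Finally, with $H^0_x=\sum_\al A_{x\al}^*A_{x\al}$,
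\begin{equation}\label{eq:Delta}
\sum_x[H_x^0,\xi_i]=-\sum_j\Delta_{ij}\xi_j,\qquad \sum_j|(e^{-s\Delta})_{ij}|\le Ce^{-3s/4}\quad(s\ge0).
\end{equation}
Indeed, $\Delta$ is the direct sum of $\omega^2$ and its transpose, and the derivatives of $e^{-s\omega^2}$ up to order four are bounded by $C(1+s)^4e^{-s}$.

\subsection{The gap criterion}

We add at most $C\log\ell$ \emph{auxiliary} fermion modes $b_i$ per site, each of charge $+1$ or $-1$, with the same numbers at every site. Physical modes have charge $+1$. After a particle-hole transformation of the negative modes, charge conservation becomes conservation of the particle number. We extend $\Omega$ by the auxiliary vacuum and include the $b_i$ among the $\xi_i$. The $\xi_i$ and their adjoints generate all operators, since $c_r=c(P\delta_r)+c((1-P)\delta_r)$.

Fix a constant $\kappa\ge1$ with $\sum_j|\Gamma_{ij}|\le\kappa^2/4$ for all $i$. A \emph{word} is a product of letters $\xi_i,\xi_i^*$; its operator norm is at most $1$. For a nonempty set of sites $S$ define
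\[
|X|=\inf\sum_a|\lambda_a|\,\kappa^{n_a},\qquad
|X|_S=\inf\sum_a|\lambda_a|\,(2\kappa)^{n_a}e^{r_a}.
\]
The infima run over all expansions $X=\sum_a\lambda_aX_a$ into words. The number $n_a$ is the length of $X_a$, and $r_a$ is the largest distance of one of its letters from $S$ (zero for the empty word). Both norms are submultiplicative, and $\|X\|\le|X|\le|X|_S$. An operator $X$ on the auxiliary modes within distance $C$ of $x$ satisfies $|X|_x\le K\|X\|$.

\begin{thm}[Gap criterion]\label{thm:crit}
Let $H\ge0$, and let $\Psi\ne0$ be a vector of definite charge with $H\Psi=0$. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item $H=\sum_x(f_xH^0_x+G_x+V_x)$. Here $f_x$ projects onto the vacuum of some auxiliary modes within distance $C$ of $x$, the operator $G_x$ is a function of the auxiliary occupation numbers with $|G_x|_x\le K$, and $V_x$ is even with $|V_x|_x\le Kt$.
\item For every $i$ there is $X_i$ with $\xi_i\Psi=X_i\Psi$ and $|X_i|_i\le K\sqrt t$.
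\item If $b_i^*b_i\psi=\psi$ for some $i$, then $\langle\psi,H\psi\rangle\ge\frac34\|\psi\|^2$.
\end{enumerate}
Then, for $\ell$ large independently of $L$, we have $\ker H=\C\Psi$, and the gap of $H$ is at least $\frac12$. Moreover, $\Psi$ is the unique ground state of a Hamiltonian in the same phase as $\mathcal N=\sum_i\xi_i^*\xi_i$.
\end{thm}

Condition (c) only asks for energy of order one, however many auxiliary modes are occupied. The rest of this section proves Theorem \ref{thm:crit}.

\subsection{Step 1: Dividing by dressed annihilators}

A \emph{creation word} is a word in the letters $\xi_j^*$ only.

\begin{lm}\label{lm:div}
Let $\Psi\neq0$ have definite charge and satisfy (b).
\begin{enumerate}[label=(\roman*)]
\item One can take each $X_i$ to be a sum of creation words with the same charge as $\xi_i$, whose total $|\cdot|_i$-weight is at most $K\sqrt t$.
\item Set $\eta_i=\xi_i-X_i$ and $m(\phi)=\max_i\|\eta_i\phi\|$. If $X\Psi=0$, then $\|X\phi\|\le2|X|\,m(\phi)$ for all $\phi$. In particular, $m(\phi)=0$ implies $\phi\in\C\Psi$.
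\end{enumerate}
\end{lm}

\begin{proof}
A nonzero word that is not a creation word has the form $Y\xi_i\xi_I^*$, where $\xi_I^*$ is a creation word with distinct indices. We have
\[
Y\xi_i\xi_I^*=\pm Y\xi_I^*\eta_i+\Big(\pm Y\xi_I^*X_i+\sum_{j\in I}\pm\Gamma_{ij}Y\xi^*_{I\setminus j}\Big).
\]
For either norm, the weight of the bracket is at most $K\sqrt t+\frac14\le\frac12$ times the weight of the original word. Iterating, we can write any $X$ as
\begin{equation}\label{eq:div}
X=X^++\sum_iR_i\eta_i ,
\end{equation}
where $X^+$ is a sum of creation words. Both the weight of $X^+$ and $\sum_i\|R_i\|$ are at most twice the weight of the expansion we started from.

For (i), replace $X_i$ by $X_i^+$ and discard the words of the wrong charge. For (ii), note that by \eqref{eq:div} the vectors $X^+\Psi$ fill the Fock space. The span of the creation words has the same dimension as the Fock space, so $X^+\Psi=0$ implies $X^+=0$. Thus $X\Psi=0$ implies $X=\sum_iR_i\eta_i$, which gives the bound. The last claim follows by taking for $X$ the projection onto $\Psi^\perp$.
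\end{proof}

From now on the $X_i$ are as in (i).

\subsection{Step 2: Commuting with the Hamiltonian}

If $X$ is even, then
\begin{equation}\label{eq:comm}
|[X,Y]|\le Ce^{-d(x,y)}|X|_x|Y|_y .
\end{equation}
Indeed, the commutator of an even word of length $n_1$ and a word of length $n_2$ is a sum of $n_1n_2\le2^{n_1+n_2}$ shorter words, each multiplied by the anticommutator of two letters. Now use \eqref{eq:Gamma}.

Write $X\approx Y$ if $|X-Y|\le K\sqrt t$. Let $H\phi=E\phi$ with $E\le\frac12$, and set $m=m(\phi)$. By Lemma \ref{lm:div},
\begin{equation}\label{eq:principle}
X\Psi=Y\Psi=0,\quad X\approx Y\qquad\Longrightarrow\qquad\|(X-Y)\phi\|\le K\sqrt t\,m .
\end{equation}

\emph{Auxiliary modes.} Let $Y_i=b_i^*\eta_i=b_i^*b_i-b_i^*X_i$. The operator $b_i^*b_i$ commutes with $f_xH_x^0+G_x$, so (a) and \eqref{eq:comm} give $[H,Y_i]\approx0$. Mode $i$ is occupied in $Y_i\phi$. Hence (c) and \eqref{eq:principle} imply
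\[
\tfrac14\|Y_i\phi\|\le\|(H-E)Y_i\phi\|=\|[H,Y_i]\phi\|\le K\sqrt t\,m .
\]
Since $\eta_i\approx b_iY_i$, another use of \eqref{eq:principle} yields
\begin{equation}\label{eq:small}
\|\eta_i\phi\|\le K\sqrt t\,m .
\end{equation}

\emph{Physical modes.} Splitting according to the first occupied mode, write $1-f_x=\sum_kR_{xk}b_k$, with at most $K$ terms and $|R_{xk}|\le K$. By (a), \eqref{eq:Delta} and \eqref{eq:comm},
\[
[H,\eta_i]\approx\sum_x[H_x^0,\xi_i]f_x\approx-\sum_j\Delta_{ij}\eta_j-\sum_{x,k}[H^0_x,\xi_i]R_{xk}\eta_k .
\]
The two outer expressions annihilate $\Psi$, and the indices $k$ are auxiliary. By \eqref{eq:principle} and \eqref{eq:small}, the vectors
\[
\zeta_i=(H-E)\eta_i\phi+\sum_j\Delta_{ij}\eta_j\phi
\]
have norm at most $K\sqrt t\,m$. We solve this system:
\[
\eta_i\phi=\int_0^\infty e^{-s(H-E)}\sum_j(e^{-s\Delta})_{ij}\,\zeta_j\,ds .
\]
Since $H-E\ge-\frac12$, the bound in \eqref{eq:Delta} gives \eqref{eq:small} for physical indices as well.

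We have shown $m\le K\sqrt t\,m$. Thus $m=0$ and $\phi\in\C\Psi$, which proves uniqueness and the gap.

\subsection{Conclusion}

It remains to identify the phase. Note that $[\mathcal N,\xi_i]=-\xi_i$. For $0\le s\le1$, obtain $X_i(s)$ from $X_i$ by multiplying each creation word of length $k$ by $s^{k+1}$, and set
\[
\eta_i(s)=\xi_i-X_i(s),\qquad \tilde H(s)=\sum_i\eta_i(s)^*\eta_i(s).
\]
The $\eta_i(s)$ annihilate $s^{\mathcal N}\Psi$ if $s>0$, and $\Omega$ if $s=0$. So Lemma \ref{lm:div}(ii) applies to them. By \eqref{eq:comm}, $[\tilde H(s),\eta_i(s)]\approx-\eta_i(s)$. An eigenvector $\phi$ of $\tilde H(s)$ with eigenvalue $E\le\frac12$ therefore satisfies
\[
\tfrac12\|\eta_i(s)\phi\|\le\|(\tilde H(s)-E+1)\eta_i(s)\phi\|\le K\sqrt t\,\max_j\|\eta_j(s)\phi\| .
\]
Hence $\tilde H(s)$ has a unique ground state and a gap of at least $\frac12$.

The terms $\eta_i(s)^*\eta_i(s)$ conserve charge. Consider a word of length $k$ whose letters lie within distance $r$ of $x$. Truncating each letter to the ball of radius $r'$ around $x$ changes the word by at most $Cke^{r-r'}$ in norm. The weights in $|\cdot|_i$ thus show that these terms and their $s$-derivatives decay exponentially, uniformly in $L$. Since $\tilde H(0)=\mathcal N$ and $\tilde H(1)\Psi=0$, Theorem \ref{thm:crit} is proved.\qed

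\section{Construction of the model}\label{sec:model}

\begin{prop}\label{prop:verify}
Let $\ell$ be large and $L=2^{J+1}\ge8$. There are $H$ and $\Psi$ which satisfy the hypotheses of Theorem \ref{thm:crit}. Moreover, $H=\sum_x\tilde h_x$, where $0\le\tilde h_x\le K$ conserves charge and is supported within distance $C$ of $x$.
\end{prop}

\subsection{Proof of the main result assuming Proposition \ref{prop:verify}}

Fix $\ell$, and let $h_x$ be the projection onto the range of $\tilde h_x$. Then $H_L=\sum_xh_x$ has kernel $\C\Psi$, and $H_L\ge H/K$ gives $\gamma_L\ge1/(2K)$. The Hamiltonians $H_L$ and $\tilde H(1)$ are nonnegative, gapped and have the same kernel, so the segment between them is a gapped path. Hence $H_L$ is in the same phase as $\mathcal N$.

After the particle-hole transformation, $\mathcal N$ is a translation-invariant band insulator. Its filled bands are the range of $1-P$ and some on-site orbitals, so its Chern number is $\pm1$. A reflection reverses the sign. Stacking copies, and again passing to range projections, produces every $\nu$. This proves Theorem \ref{thm:main}.\qed

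\subsection{The network}

A \emph{block of scale} $j\in\{0,\dots,J\}$ is a dyadic square $B\subset\Lam_L$ of side $2^j$. For $j<J$, its parent $\hat B$ is the block of scale $j+1$ containing it. Let $N(B)$ be the union of $B$ and the adjacent blocks of the same scale, diagonal ones included. Then $N(B)\subset N(\hat B)$, and $N(B)=\Lam_L$ at scale $J$. We write $N_j(x)=N(B)$ for the block $B\ni x$ of scale $j$. We color the blocks of each scale by their block coordinates modulo $4$, and we order the $16$ colors. The blocks in $N(B)$ have distinct colors.

The network is a directed acyclic graph whose vertices are called \emph{cells}. It consists of disjoint directed paths, called \emph{wires}. A block $B$ of scale $j<J$ has the following wires, whose cells are said to have scale $j$:
\begin{itemize}
\item an up-wire $\Up_B$ and a down-wire $\Dn_B$;
\item a link $\Lk_{B,B'}$ for each block $B'\subset N(\hat B)\setminus N(B)$ of scale $j$.
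\end{itemize}
A block of scale $J$ only has an up-wire, consisting of one \emph{terminal} cell. There are arrows from the last cell of one wire to the first cell of another as follows:
\[
\Up_B\to\Up_{\hat B},\qquad \Up_B\to\Lk_{B,B'}\to\Dn_{B'},\qquad \Dn_{\hat B}\to\Dn_B .
\]
The first cell of $\Up_{\{x\}}$ is the \emph{source} $x$, and the last cell of $\Dn_{\{y\}}$ is the \emph{sink} $y$.

\emph{Locks.} Each block has a lock, which is carried by several cells. The source $x$ carries the locks of the nine sites of $N_0(x)$. For $B$ of scale $j<J$, each block of scale $j+1$ in $N(\hat B)$ has its lock on one interior cell of $\Up_B$. These cells are distinct and appear in the order of the colors. Finally, the last cell of $\Dn_B$ carries the lock of $B$. A path \emph{holds} $B$ if one of its cells carries the lock of $B$.

\emph{Guards.} For $B$ of scale $j<J$, let $\mathcal Z_B$ be the set of cells $u$ on up-wires such that the paths from the sources to $u$ hold $B$ but not $\hat B$. This set consists of at most $45$ segments. On the up-wires of scale $j-1$ that carry the lock of $B$, it contains the cells from that lock onward. On the wires $\Up_{B'}$ of scale $j$ with $B\subset N(B')$, it contains the cells before the lock of $\hat B$. Each $u\in\mathcal Z_B$ is \emph{guarded} by its own interior cell of $\Dn_B$. The guards appear in reverse order: if $u\to u'$ and both lie in $\mathcal Z_B$, the guard of $u'$ comes first.

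Two distinct cells \emph{conflict} if they carry a common lock or if one guards the other. They are \emph{neighbors} if they conflict or are joined by an arrow. A cell has at most $C$ neighbors, and their scales differ from its own by at most one.

\begin{lm}\label{lm:net}
No directed path from a source contains two conflicting cells. The wires can be chosen, and their cells placed on $\Lam_L$, so that:
\begin{enumerate}[label=(\roman*)]
\item the length of a wire of scale $j<J$ depends only on its type and on $j$, and lies between $2^{j+2}$ and $C2^j$;
\item each site has at most $C$ cells, neighbors are within distance $C$, and the source and the sink $x$ are within distance $1$ of $x$.
\end{enumerate}
\end{lm}

\begin{proof}
On up-wires, a path from the source $x$ meets each lock at most once, and it meets the lock of a block $B$ of scale $j$ only if $B\subset N_j(x)$. It can enter $\Dn_B$ only if $B\not\subset N_j(x)$. In that case it has met neither the lock of $B$ nor $\mathcal Z_B$. This proves the first claim.

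For $0\le j\le J$, let $\mathcal G_j$ be the grid of sites that have a coordinate equal to $2^j$ modulo $2^{j+1}$. Each site lies on at most two grids. Give each block $B$ of scale $j$ a point $z_B\in\mathcal G_j$ within distance $2^j$ of $B$. Run $\Up_B$ from $z_B$ to $z_{\hat B}$, passing through $z_{B'}$ at each interior cell that carries a lock $B'$. Run $\Lk_{B,B'}$ from $z_{\hat B}$ to $z_{\hat B'}$. Run $\Dn_B$ from $z_{\hat B}$ to $z_B$, retracing the segments of $\mathcal Z_B$ backward on the way, those of scale $j$ first. Include in each wire an excursion of length at least $2^j$ along $\mathcal G_j$.

Each route can be composed of at most $C$ self-avoiding lattice paths of length at most $C2^j$ in $\mathcal G_{j-1}\cup\mathcal G_j\cup\mathcal G_{j+1}$. A site is therefore visited by boundedly many scales, and boundedly often by each. To obtain (i), place up to $C$ consecutive cells at each step of a route. Do this first for the up-wires and then for the others.
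\end{proof}

\subsection{Trails}

A \emph{trail} $w$ consists of a directed path starting at a source, a label $\al\in\{1,\dots,4\ell^2\}$, a tape symbol on each cell, and one distinguished cell, the \emph{head}, which carries a state. One tape symbol is called blank. We require the blank cells to form a possibly empty initial segment that does not extend beyond the head. There are two kinds of trails.
\begin{itemize}
\item In an \emph{open} trail the head is the last cell, is blank, and has the state ``open''. The trail is \emph{rising} if its head is on an up-wire, and \emph{falling} otherwise.
\item In a \emph{closed} trail the head is in one of at most $K$ states of a machine, which is described below and uses at most $C$ tape symbols.
\end{itemize}
Let $|w|$ be the number of cells of $w$. Two trails are \emph{compatible} if no cell of one equals or conflicts with a cell of the other.

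A trail is stored by writing an \emph{entry} in each of its cells. The entry lists the predecessor and successor on the path, if any, the label, the tape symbol, and either the head state or the direction toward the head. There are at most $K$ entries. We give each cell $C\log\ell$ auxiliary modes, half of each charge. Their vacuum represents an empty cell, and the entries are represented by distinct nonvacuum occupation-number states. We choose these so that an open head has the charge opposite to that of $c^\al$, while all other entries are neutral. By adding isolated dummy cells, we may assume that all sites have equally many cells.

A \emph{configuration} is an occupation-number state of all auxiliary modes. It is \emph{legal} if it represents a set $W$ of pairwise compatible trails. Legality is a conjunction of conditions on single cells and on pairs of neighbors. This uses that the network is acyclic, and the first claim of Lemma \ref{lm:net}.

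Let $a_w^*$ be the product, over the cells of $w$, of the operators $|\text{entry}\rangle\langle\text{empty}|$. At most one factor is odd, so their order is irrelevant.

\subsection{Amplitudes}

For a cell $u$ of scale $j$, set $\tau_u=t^{j+1}$ on up-wires and $\tau_u=t^{2(j+1)}$ elsewhere. Let $\tau(w)=\prod_{u\in w}\tau_u$. To an open trail with source $x$ and label $\al$ we assign the operator
\begin{equation}\label{eq:O}
O_w=\tau(w)^{-1}\times\begin{cases}
A_{x\al}^{N(B)}&\text{if the head is on }\Up_B,\\
-A_{x\al}^{B'}&\text{if the head is on }\Lk_{B,B'}\text{ or }\Dn_{B'}.
\end{cases}
\end{equation}
If the head is neither a sink nor terminal, then
\begin{equation}\label{eq:advance}
O_w=\sum_{w'}\tau_{\mathrm{head}(w')}\,O_{w'},
\end{equation}
where $w'$ runs over the extensions of $w$ by one cell. At the end of $\Up_B$ this is the identity $A^{N(B)}=A^{N(\hat B)}-\sum_{B'}A^{B'}$. At the end of a down-wire it is the splitting of a block into four. Elsewhere it is immediate.

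Closed trails are assigned numbers. In one step, the machine at the head $u$ changes its state and does one of two things. It may write a nonblank symbol and move to an adjacent cell of the trail. If $u$ is the last cell, it may instead delete $u$ and move back, or disappear if $u$ was the only cell. Depending on $u$ and its entry, there are at most $K$ possible steps (perhaps none), each with an amplitude $\lambda$ of modulus at most $1$. We define
\begin{equation}\label{eq:machine}
O_w=\tau_u\sum_{\text{steps }w\to w'}\lambda\,O_{w'},\qquad O_\emptyset=1 .
\end{equation}
Since $Kt<1$, this finite linear system has a unique solution. It is the sum over all runs that delete $w$ completely.

\begin{lm}\label{lm:machine}
The machine can be chosen so that the following holds. Let $w$ be an open trail with label $\al$ whose head is the sink $y$. For suitable initial states indexed by $\beta$, let $w_\beta$ be the closed trail obtained by giving the head the state $\beta$. Then
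\begin{equation}\label{eq:sink}
O_w=t\sum_\beta c^\al_{y\beta}\,O_{w_\beta}.
\end{equation}
\end{lm}

\begin{proof}
For $\mu=1,2$ and each block $B$ of scale $i<J$, we give $2^i$ cells a permanent $\mu$-mark. These cells lie on $\Up_B$ if $B$ is in the lower half of $\hat B$ in direction $\mu$, and on $\Dn_B$ otherwise. Suppose that $w$ starts at $x$ and uses the link $\Lk_{B,B'}$ of scale $j$. The number of $\mu$-marks on $w$ is
\[
k_\mu=(y_\mu\bmod2^{j+1})-(x_\mu\bmod2^{j+1})+2^{j+1}-1\in[0,2^{j+2}).
\]
So the link and $k_\mu$ together determine $y_\mu-x_\mu$.

The machine guesses $k_1,k_2$ and checks its guess. In a first sweep from the sink to the source, it copies the marks to the tape and writes a clock mark on every cell. While crossing the link it chooses $k_\mu'\in[0,2^{j+2})$, by writing a $\mu$-countermark on the first $k'_\mu$ link cells that it meets. The decision to stop writing has an amplitude $\lambda_\mu(k_\mu')$, which may depend on the link and on $\al,\beta$. This is allowed because steps may depend on the cell. All other amplitudes equal $1$.

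In each further sweep, the machine erases the first, third, fifth, \dots\ mark of each of the five kinds. It halts, contributing zero, if the numbers of $\mu$-marks and $\mu$-countermarks that it met have different parity. These sweeps compare $k_\mu$ and $k'_\mu$ digit by digit. When no clock marks remain, the comparison is complete. The machine then goes to the last cell and deletes the trail.

Only the run with $k'=k$ deletes the trail. Its itinerary depends only on $|w|$, and it visits each cell at most $C(j+1)$ times. By Lemma \ref{lm:net}(i),
\[
t\,\tau(w)\,O_{w_\beta}=\Theta_j\,\lambda_1(k_1)\lambda_2(k_2),\qquad \Theta_j\ge e^{-C\ell(j+1)^22^j},
\]
where $\Theta_j$ depends only on $j$. Thus \eqref{eq:sink} holds provided that
\[
\lambda_1(k_1)\lambda_2(k_2)=-\Theta_j^{-1}g^1_{\al\beta}(y_1-x_1)\,g^2_{\al\beta}(y_2-x_2).
\]
The blocks $B,B'$ are not adjacent, so in one direction $\mu$ we have $|y_\mu-x_\mu|>2^j$ for all $x\in B$, $y\in B'$. By \eqref{eq:A}, the corresponding factor is at most $Ce^{-\ell^24^j}$, and the other is at most $C$. For large $\ell$ we have $C^2\Theta_j^{-1}e^{-\ell^24^j}\le1$ for all $j$. Hence the $\lambda_\mu$ can be chosen with modulus at most $1$.
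\end{proof}

\subsection{The ground state}

Let $w$ be an open trail whose head has scale $j$. Its \emph{rank} is $j$ if it is rising or if its head is the last cell of a down-wire. Otherwise its rank is $j+1$. By inspection of \eqref{eq:O}, a trail of rank $r$ holds every block of scale $r$ that meets the support of $O_w$. Compatible open trails of equal rank therefore have operators $O_w$ with disjoint supports.

The operators $Z_w=a_w^*O_w$ are even and neutral. For compatible trails they commute if the ranks are equal, or if one trail is closed. We define
\begin{equation}\label{eq:Psi}
\Psi=\sum_{W\text{ legal}}\Psi_W,\qquad \Psi_W=\prod_{w\in W}Z_w\,\Omega,
\end{equation}
where \emph{trails of higher rank act first}. The vector $\Psi$ has definite charge. It is nonzero because $\Psi_\emptyset=\Omega$.

Let $v=v(x,\al)$ be the open trail with label $\al$ that consists of the source $x$ alone. It has rank $0$, so $Z_v$ may be taken to act last:
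\begin{equation}\label{eq:birth}
\Psi_{W\cup v}=t^{-1}a_v^*A_{x\al}^{N_0(x)}\,\Psi_W\qquad\text{if $v$ is compatible with $W$.}
\end{equation}

Now let $w$ be a trail of a legal configuration $W$, with head $u$ of scale $j$. We call $w$ and its head \emph{free} in the following five cases. In each of them we rewrite $\Psi_W$.
\begin{enumerate}[label=(R\arabic*)]
\item \emph{Advance.} The trail is open, $u$ is neither a sink nor terminal, and all one-cell extensions $w'$ are compatible with $W\setminus w$. We insert \eqref{eq:advance}. The ranks of $w$ and all $w'$ lie in a set $\{r,r+1\}$. So each of $Z_w,Z_{w'}$ can be placed between the other factors of rank $\le r$ and those of rank $>r$, and the resulting products are correctly ordered.
\item \emph{Push.} The trail is falling, and the cell $g$ after $u$ guards the head $u'$ of a rising trail $v\in W$. If $|v|=1$, we remove $v$ by \eqref{eq:birth}. Otherwise let $v^-$ be $v$ shortened by one cell. Any extension of $v^-$ other than $v$ ends on the first cell of a link, so it is compatible with $W\setminus v$. We solve the relation (R1) for $v^-$ for the term containing $v$. In every resulting term $u'$ is empty, and we then advance $w$ by (R1). All terms contain the factor $\tau_g/\tau_{u'}\le t^{j+1}$.
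\item \emph{Close.} The trail is open and $u$ is a sink. The rank is $0$, so $Z_w$ may be taken to act last. We insert \eqref{eq:sink}.
\item \emph{Compute.} The trail is closed. We insert \eqref{eq:machine}.
\item \emph{Exit.} The trail is open and $u$ is terminal. The rank is $J$, so $Z_w$ may be taken to act first. Since $O_w$ is a multiple of the full operator $A_{x\al}$, we get $\Psi_W=0$.
\end{enumerate}
In all cases we obtain an identity
\begin{equation}\label{eq:rule}
\Psi_W=\sum_{W'}T_{WW'}\Psi_{W'},\qquad |T_{WW'}|_u\le Kt^{j+1},
\end{equation}
with at most $K$ legal configurations $W'$. Each $W'$ agrees with $W$ beyond four neighbor steps from $u$, and has at most one occupied cell fewer.

The operator $T_{WW'}$ conserves charge and is local. It replaces the entries of $W'$ by those of $W$ on the cells where they differ. In (R1) and (R4) this replacement is even and involves no cell of another trail, so it commutes with the other factors in \eqref{eq:Psi}. In \eqref{eq:birth} and (R3) it is accompanied by physical operators near $u$, and there the factor concerned already stands on the left.

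\subsection{The Hamiltonian}

The \emph{pattern} of a configuration at $u$ is its restriction to the cells within ten neighbor steps of $u$. For a legal configuration, the pattern determines whether $u$ is a free head, and it determines the operators in \eqref{eq:rule}. Let $p_u$ project onto the patterns of legal configurations with a free head at $u$. Let $T_u=p_uT_u$ be the local operator whose blocks are the $T_{WW'}$. Let $q_u$ project onto the patterns that occur in no legal configuration. Finally, let $f_x$ project onto the states in which the source $x$ and all cells in conflict with it are empty. We set
\begin{equation}\label{eq:H}
\begin{gathered}
F_{x\al}=f_x\big(A_{x\al}^{N_0(x)}-t\,a_{v(x,\al)}\big),\qquad F_u=p_u-T_u,\\
H=\sum_{x,\al}F_{x\al}^*F_{x\al}+\sum_u\big(F_u^*F_u+q_u\big).
\end{gathered}
\end{equation}

\begin{lm}\label{lm:ff}
$H\Psi=0$.
\end{lm}

\begin{proof}
Clearly $q_u\Psi=0$, and \eqref{eq:birth} gives $F_{x\al}\Psi=0$. Consider the component of $F_u\Psi$ on a configuration $W$ with $p_u=1$. If $W$ is legal, it vanishes by \eqref{eq:rule}. Otherwise $W$ violates a condition that involves a cell outside the pattern. The cells in that condition are not changed by $T_u$. So all $W'$ that contribute are illegal too, and the component again vanishes.
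\end{proof}

\section{Verification of the gap criterion}\label{sec:verify}

\subsection{Step 1: Absence of deadlock}

\begin{lm}\label{lm:chain}
In a legal configuration, every trail $w$ that is not free can be assigned a \emph{blocker}: another trail, which occupies a cell within two steps of the head of $w$. This cell is determined by the pattern at that head. Starting from any trail and passing repeatedly to the blocker, one reaches a free trail. The resulting chain has at most $19$ heads of each scale.
\end{lm}

\begin{proof}
A trail $w$ that is not free is open, and its head has successors. None of them is occupied. This is clear for a cell with only one predecessor. The remaining cases are the first cells of $\Up_{\hat B}$ and $\Dn_B$, and there both $w$ and the occupant would hold $\hat B$. Hence a successor conflicts with an occupied cell. We select such a cell by a fixed rule and call its trail $v$ the blocker. By Lemma \ref{lm:net}, $v\ne w$.

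Suppose that $w$ is falling. Its head is then on some $\Dn_B$, of scale $j$ say. The conflict is not at the lock of $B$, since all other cells with this lock lie in $\mathcal Z_B$, and $w$ would already contain their guards. So the next cell guards a cell $u'\in\mathcal Z_B$ of $v$. The successor of $u'$ on the up-wires either is guarded by a cell of $w$, or carries the lock of $\hat B$, which $w$ holds. It therefore does not belong to $v$. If $v$ were rising, its head would be $u'$, and $w$ would be free by (R2). If $v$ is falling, it leaves the up-wires at $u'$. Then $u'$ is the last cell of its wire, and such cells of $\mathcal Z_B$ have scale $j-1$. We conclude that $v$ is closed, or is falling with a head of scale less than $j$.

Suppose that $w$ and $v$ are both rising. Then $w$ waits for a lock that $v$ holds. If $v$ also waits for a lock, that lock is strictly later in the order by scale and then color.

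A chain thus consists of rising trails, with at most $17$ heads per scale, followed by falling trails of strictly decreasing scale, followed by at most one closed trail. In particular, it ends.
\end{proof}

\subsection{Step 2: The energy of an occupied cell}

\begin{lm}\label{lm:c}
Condition (c) of Theorem \ref{thm:crit} holds.
\end{lm}

\begin{proof}
Fix a cell $u_0$, and let $\psi=\sum_W\psi_W$ be supported on configurations in which $u_0$ is not empty. Only such configurations are considered in this proof. For legal $W$, form the chain that starts from the trail through $u_0$, and let $u(W)$ be the free head at its end. For illegal $W$, choose a cell with $q_u=1$. For each $W$ we keep only the $W$-component of the corresponding vector $F_{u(W)}\psi$ or $q_u\psi$. This gives
\[
\langle\psi,H\psi\rangle\ge\|\psi-\mathcal T\psi\|^2,
\]
where row $W$ of $\mathcal T$ is row $W$ of $T_{u(W)}$ for legal $W$, and zero otherwise. By \eqref{eq:rule}, the norms of the blocks in each row sum to at most $Kt$.

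Now fix a column $W'$, and let $\mathcal T_{WW'}\ne0$. We claim that $u=u(W)$ is within $20$ steps of a head in the chain of $W'$. Suppose not. A trail of $W'$ whose head is more than four steps from $u$ is also a trail of $W$. So the two chains start with the same trail. The patterns at its head agree, so in both configurations it is free, or in both it is blocked by the same cell. Repeating this argument, the two chains coincide. But the chain of $W$ ends at $u$, a contradiction.

By Lemma \ref{lm:chain} there are therefore at most $C$ possible cells $u$ of each scale, and for each of them at most $K$ configurations $W$. The column sum is at most $K\sum_jt^{j+1}\le Kt$. The Schur test gives $\|\mathcal T\|\le Kt$, and $(1-Kt)^2\ge\frac34$.
\end{proof}

\subsection{Step 3: Diluteness of the trails}

\begin{lm}\label{lm:b}
Condition (b) of Theorem \ref{thm:crit} holds.
\end{lm}

\begin{proof}
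We use an inequality of Kirkwood--Salsburg type \cite{R}. For legal $W$, let $a_W=\prod_{w\in W}a_w$ in any order, and let $|W|=\sum_{w\in W}|w|$. Define $\rho(\emptyset)=1$ and
\[
\rho(W)=\inf\{|X|_W:\ X\Psi=a_W\Psi\},
\]
where the subscript refers to the sites of the cells of $W$. We claim that
\begin{equation}\label{eq:KS}
\rho(W)\le t^{|W|/2}.
\end{equation}

Let $W\neq\emptyset$. By Lemma \ref{lm:chain}, it has a free head $u$. Consider the cells within ten steps of $u$ that do not belong to $W$, and let $\Pi$ project onto the states in which all of them are empty. Since $F_u\Psi=0$,
\[
\Pi a_W\Psi=\Pi a_Wp_u\Psi=\Pi a_WT_u\Psi=\sum_{W'}R_{W'}a_{W'}\Psi ,
\]
with $W'$ as in \eqref{eq:rule} and $|R_{W'}|_u\le Kt$. Next, split $1-\Pi$ according to the first occupied cell $u'$ and the trail $v$ that occupies it. Since $\Psi$ is supported on legal configurations,
\[
(1-\Pi)a_W\Psi=\sum_{u'}\sum_{v\ni u'}\pm\Pi_{u'}\,a_v^*\,a_{W\cup v}\Psi .
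\]
Here $v$ is compatible with $W$, and $\Pi_{u'}$ requires the earlier cells to be empty.

At most $K^k$ trails with $k$ cells pass through a given cell. For such a trail $|a_v^*|_u\le K^k$, and $|X|_W\le e^{Ck}|X|_{W\cup v}$. Similarly $|X|_W\le C|X|_{W'}$ for $W'\neq\emptyset$. Let $\rho_*=\max_Wt^{-|W|/2}\rho(W)$, which is finite. Using $|W'|\ge|W|-1$, we find
\[
t^{-|W|/2}\rho(W)\le\Big(K\sqrt t+\sum_{k\ge1}(K\sqrt t)^k\Big)\rho_*\le\tfrac12\rho_* .
\]
So the maximum is attained at $W=\emptyset$, which proves \eqref{eq:KS}.

For a mode $b_i$ of a cell $u$ we have $b_i\Psi=\sum_{w\ni u}b_ia_w^*a_w\Psi$. By \eqref{eq:KS}, this equals $X_i\Psi$ with $|X_i|_i\le\sum_{k\ge1}(K\sqrt t)^k\le K\sqrt t$.

For the physical modes, $F_{x\al}\Psi=0$ gives
\[
A_{x\al}\Psi=\big(A_{x\al}-A_{x\al}^{N_0(x)}\big)\Psi+A_{x\al}^{N_0(x)}(1-f_x)\Psi+t\,f_xa_{v(x,\al)}\Psi .
\]
By \eqref{eq:A},
\begin{equation}\label{eq:tail}
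\big|A_{x\al}-A_{x\al}^{N_0(x)}\big|_x\le Ke^{-\ell^2}.
\end{equation}
In the second term we write $1-f_x=\sum_kR_{xk}b_k$ as in Section \ref{sec:crit}, and use the result for auxiliary modes. Hence $A_{x\al}\Psi=X\Psi$ with $|X|_x\le K\sqrt t$. The same follows for $\xi_i=\sum_jQ_{ij}A_j$ by \eqref{eq:Gamma}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:verify}]
Let $\tilde h_x$ collect the terms of \eqref{eq:H} that are indexed by $x$ or by a cell at $x$. By Lemma \ref{lm:net}, it has the stated properties. By Lemma \ref{lm:ff}, $H\Psi=0$. Let $G_x$ be the sum of $p_u+q_u$ over the cells at $x$, and let $V_x=\tilde h_x-f_xH_x^0-G_x$. Then \eqref{eq:rule} and \eqref{eq:tail} give $|V_x|_x\le Kt$, which is condition (a). Conditions (b) and (c) are Lemmas \ref{lm:b} and \ref{lm:c}.
\end{proof}

\section{Finite-size criteria and the Chern number}\label{sec:nogo}

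We combine Knabe's argument \cite{Kn}, in the Cauchy--Schwarz form of \cite{L,LN}, with the unique factorization argument mentioned in \cite{KF}. The observation that connects them is that a finite-size criterion cannot detect a twist.

\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Fix $\theta$ and write $h_x,H_B,H$ for the twisted operators. On the support of $H_B$ the twist can be removed by a gauge transformation, so $H_B^2\ge\gamma H_B$ still holds. Let $n_{xy}$ be the number of $m\times m$ squares that contain both $x$ and $y$. Then
\[
m^2H^2-\sum_BH_B^2=\frac12\sum_{x\neq y}(m^2-n_{xy})\{h_x,h_y\}.
\]
Terms with $d(x,y)>2R$ are nonnegative. For the others, $0\le m^2-n_{xy}\le4Rm$ and $\{h_x,h_y\}\ge-h_x-h_y$. So the right side is at least $-C_RmH$, and
\[
H^2\ge(\gamma-C_R/m)H .
\]
Thus no $H_L(\theta)$ has spectrum in $(0,\gamma-C_R/m)$. By continuity, $p=\dim\ker H_L(\theta)$ is independent of $\theta$, and it is positive because it is positive at $\theta=0$.

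The matrix entries of $H_L(\theta)$ lie in the ring $\mathcal R=\C[z_1^{\pm1},z_2^{\pm1}]$, where $z_\mu=e^{i\theta_\mu}$. A minor that vanishes for all $\theta$ is zero in $\mathcal R$. So the kernel over the field of fractions also has dimension $p$. Since $\mathcal R$ is a unique factorization domain, the top exterior power of this kernel is spanned by a vector $\sigma$ with coprime entries in $\mathcal R$.

Given $\theta$, choose a minor of maximal size that is nonzero at $\theta$. Cramer's rule gives kernel vectors $v_1,\dots,v_p$ with entries in $\mathcal R$ that are linearly independent at $\theta$. By coprimality, $v_1\wedge\dots\wedge v_p=f\sigma$ with $f\in\mathcal R$. Hence $\sigma$ does not vanish at $\theta$. It is therefore a nowhere vanishing section of the determinant of the ground state bundle, and the Chern number is zero.
\end{proof}

\end{document}
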